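# Real Brown–Peterson theory and connective higher real K-theories at all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct the $C_p$-ring spectrum $BP_{\mu_p}$ conjectured by Hill, Hopkins and Ravenel, as an $\mathbb E_2$-ring. From it we construct $C_{p^k}$-equivariant $\mathbb E_1$-rings generalizing the 2-primary theories $BP^{((G))}\langle m\rangle$. These map equivariantly to Lubin–Tate theory, and their connective fixed points are fp spectra. As an application we prove the divisibility predicted by Levy for Euler characteristics of finite spectra, at all odd primes and all heights.

## 1. Introduction

### Previous results

At $p=2$, Hill–Hopkins–Ravenel [HHR] built the spectra $BP^{((G))}\langle m\rangle$ from Real bordism. They are connective models of Lubin–Tate theories with cyclic group actions [BHSZ]. Carrick–Hill [CH] proved that their fixed points are fp spectra in the sense of [MR], so their Adams spectral sequences are computable in principle. Carrick [Ca] computes the case $G=C_4$, $m=1$.

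Equivariant ring structures on these spectra have been available only at heights at most 2. Quinn–Zhu [QZ] construct $\mathbb E_\sigma$-structures, which give no equivariant multiplication. They also announce work with Carrick, Hill and Stewart on associative multiplications at $p=2$.

At odd primes the starting point has been missing. Hill, Hopkins and Ravenel asked for a $C_p$-*ring* spectrum $BP_{\mu_p}$ with underlying spectrum $BP^{\otimes(p-1)}$ and geometric fixed points $\mathbb F_p$. Hahn–Senger–Wilson [HSW] record this question, calling the search for such an analogue "one of the most intriguing problems in stable homotopy theory today". They also ask for a ring $BP\langle1\rangle_{\mu_p}$ mapping to $E_{p-1}$, generalizing $\mathrm{tmf}(2)$ at $p=3$.

Hu–Kriz–Somberg–Zou [HKSZ] construct a candidate for $BP_{\mu_p}$ as a spectrum, leaving open both a ring structure and maps to Lubin–Tate theory. Behrens–Hopkins [BH] realize certain higher real K-theories as summands of $K(h)$-local topological automorphic forms for $p\le7$.

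### New results

Everything is $p$-local, and $\mathbb Z$ means $\mathbb Z_{(p)}$. Fix $k,m\ge1$ and put
$$q=p^{k-1},\qquad e=(p-1)q,\qquad h=em,\qquad n_i=2p^i-2.$$
Let $G=C_{p^k}=\langle\gamma\rangle$, $g=\gamma^q$ and $C=\langle g\rangle$. Let
$$L=\mathbb Z[C]/(1+g+\dots+g^{p-1}),\qquad \Lambda=\mathrm{Ind}_C^GL.$$

**Theorem A.** There is an $\mathbb E_2$-ring $M=BP_{\mu_p}$ with $C$-action such that:

1. its underlying homotopy ring spectrum is $BP^{\otimes(p-1)}$;
2. $\pi_*M\cong\mathrm{Sym}(\bigoplus_{i\ge1}Lt_i)$ equivariantly, with $|t_i|=n_i$;
3. it lifts to an $\mathbb E_2$-algebra in genuine $C$-spectra with geometric fixed points $\mathbb F_p$.

Below, $\mathcal O$ is a local finite étale $\mathbb Z$-algebra with residue field $\mathbb F$.

**Theorem B.** There is an $\mathbb E_1$-ring $R$ with $G$-action such that, equivariantly,
$$\pi_*R\cong\mathrm{Sym}(\Lambda t_1\oplus\dots\oplus\Lambda t_m).$$
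There are equivariant $\mathbb E_1$-maps $N_C^GM\to R\to E$, where $E$ is a Lubin–Tate theory of height $h$ and $G$ acts on $E$ through an embedding in the Morava stabilizer group.

After extending scalars to some $\mathcal O$, one can choose $R$ so that $\pi_*R$ is free over $\mathcal O[v_1,\dots,v_h]$ of finite rank prime to $p$. For $p=2$ no extension is needed.

**Theorem C.** Choose $R$ as in the last part of Theorem B, with $\mathbb F\supseteq\mathbb F_{p^m}$. The $\mathbb E_1$-ring $eo=\tau_{\ge0}R^{hG}$ has finite type, and its $p$-completion is an fp spectrum of type $h$. The higher real K-theory $E^{h(G\times\mu_{p^m-1})}$ is a direct factor of the ring $L_{K(h)}eo$.

For a finite spectrum $K$ of type greater than $h$, put
$$\chi_h(K)=\sum_i(-1)^i\log_p|BP\langle h\rangle_iK|.$$
Levy [Le, Question 7.4] asks whether the image of $\chi_h$ is generated by the order of a maximal finite $p$-subgroup of the Morava stabilizer group.

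**Theorem D.** If $(p-1)p^{k-1}$ divides $h$, then $p^k$ divides $\chi_h(K)$. In particular, if $\mathbb S/(p^{i_0},v_1^{i_1},\dots,v_h^{i_h})$ exists, then $p^k$ divides $i_0i_1\cdots i_h$.

The case $p=2$ is the theorem of [CH]. For odd $p$, the nontrivial finite $p$-subgroups of the stabilizer group are exactly the $C_{p^k}$ with $(p-1)p^{k-1}\mid h$ [He]. So the theorems cover all of them, and Theorem D proves the divisibility half of Levy's prediction at every odd prime.

We do not prove that this divisibility is sharp, and we do not treat $Q_8$. Theorem C gives a direct factor rather than the whole localization; the classical 2-primary models have the same limitation [QZ].

### Method

We attach one cell with nonfree action, and after that only free cells, which carry no equivariant obstructions. One nonfree $\mathbb E_2$-cell suffices for $M$, and one nonfree $\mathbb E_1$-cell suffices to kill all generators above a given degree. The reason is Lemma 2.1: in the bar construction, the Tate class of each generator cancels the norm of the preceding one.

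The cellular approach follows Priddy [Pr], Wilson [Wi] and Hahn–Wilson [HW].

## 2. Preliminaries

Group actions are Borel, and $X^t$ denotes the $C$-Tate spectrum. We write $Q$ for indecomposables and $\mathrm{tr}$ for the sum over a group.

Put $\mathcal A=\mathbb F_p\otimes\mathbb F_p$ and $d_i=2p^{i-1}-1$. Let $\epsilon_i\in\pi_{d_i}\mathcal A$ and $\zeta_i\in\pi_{n_i}\mathcal A$ be the conjugates of Milnor's $\tau_{i-1}$ and $\xi_i$. For $p=2$, take the conjugates of $\xi_i$ and $\xi_i^2$ instead.

### 2.1. Lattices

Every $C$-lattice is a sum of copies of $\mathbb Z$, $L$ and $\mathbb Z[C]$. Grade Tate cohomology $\hat H$ modulo 2. Then $\hat H(\mathbb Z)=\mathbb F_p$ is even and $\hat H(L)=\mathbb F_p$ is odd. So $\hat H$ satisfies the Künneth formula on lattices, and it vanishes exactly on the free ones. Jordan forms modulo $p$ show that a $G$-lattice which is free over $C$ is free over $G$.

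Consider the exact sequences
$$0\to\mathrm{Sym}^{r-1}\mathbb Z[C]\to\mathrm{Sym}^r\mathbb Z[C]\to\mathrm{Sym}^rL\to0.$$
They show that $\hat H(\mathrm{Sym}\,L)$ has basis $w^r,\eta w^r$ for $r\ge0$. Here $\eta$ generates $\hat H(L)$, and $w$ is the product of the conjugates of a generator of $L$. In particular $\hat H^{\rm odd}(\mathrm{Sym}^pL)=0$.

**Lemma 2.1.** Let $P$ be a graded polynomial algebra with $C$-action. Suppose $QP$ is $L$ in degrees $2p^a,2p^{a+1},\dots,2p^b$ and zero otherwise. Suppose also that $P_{2p^j}$ is free for $a<j\le b$.

1. $\hat H(P)$ has basis $w_b^r,\eta w_b^r$ for $r\ge0$. Here $\eta$ is odd of internal degree $2p^a$, and $w_b$ is even of internal degree $2p^{b+1}$.
2. For $a<a'\le b$, the quotient of $P$ by its generators of degree less than $2p^{a'}$ satisfies the same hypotheses, with $a'$ in place of $a$.

*Proof.* Let $P^j$ be the subalgebra generated in degrees at most $2p^j$. Let $w_j\in P^j$ be the product of the conjugates of a lift of a generator of $Q_{2p^j}P$.

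Assume (1) for $P^{j-1}$. Then $w_{j-1}$ spans $\hat H(P^{j-1}_{2p^j})$. In the sequence
$$0\to P^{j-1}_{2p^j}\to P_{2p^j}\to L\to0,$$
the middle term is therefore free exactly when the connecting map sends the generator $\eta_j$ of $\hat H(L)$ to a nonzero multiple of $w_{j-1}$.

Filter $P^j$ by degree in the last generators. The resulting spectral sequence is linear over $\hat H(P^{j-1})[w_j]$, and its first page is free over this ring on $1,\eta_j$. The differential $\eta_j\mapsto w_{j-1}$ leaves the permanent cycles $w_j^r,\eta w_j^r$. This proves (1). Part (2) follows by the same induction and naturality of the connecting map. ∎

### 2.2. Cells

Call a ring *connected* if it is connective of finite type and $\pi_0$ is the ground ring.

Attaching $\mathbb E_r$-cells along $X\to A$ means freely adjoining a nullhomotopy. If the underlying spectrum of $X$ is a sum of $(n-1)$-spheres, we speak of $n$-cells with *cell module* $H_{n-1}X$. The cells are *free* if $X$ is induced from the trivial group. Free cells can be attached along any equivariant homomorphism $F\to\pi_{n-1}A$ from a free module. An equivariant map $A\to T$ extends over them exactly when $F\to\pi_{n-1}T$ is zero.

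For a connected $\mathbb E_2$-ring $A$, put
$$\Gamma(A)=\pi_*\mathrm{Bar}^{(2)}(\mathbb Z\otimes A),\qquad P(A)=\Gamma(A)^\vee.$$
We use the following standard facts for $r=1,2$; see [BM], [GKR, §§11, 13] and [HA, §5.2].

**(C1)** An $\mathbb E_r$-cell of dimension $n$ contributes a cell of dimension $n+r$ to the $\mathbb E_r$-coalgebra $\mathrm{Bar}^{(r)}$.

**(C2)** For a map of connected $\mathbb E_r$-algebras, the lowest nonzero homotopy group of the cofiber agrees naturally with that of the cofiber on $\mathrm{Bar}^{(r)}$, shifted by $r$.

**(C3)** If $H_*A$ is polynomial on even generators, then $\Gamma(A)$ is even and torsion-free, and $P(A)$ is polynomial. The double suspension $QH_*A\to\Gamma_{*+2}(A)$ is the split injection dual to $P(A)\to QP(A)$. (Both bar spectral sequences collapse.)

**(C4)** Let $A'$ be obtained from $A$ by attaching $n$-cells with cell module $F$. Given a map $A'\to T$, we may alter its nullhomotopies by any $\delta:F\to\pi_nT$, equivariantly if the cells are free and $\delta$ is equivariant. For a connected ring $X$, this alters $X_nA'\to X_nT$ by the composite
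$$X_nA'\to X_n(A'/A)=F\xrightarrow{\delta}\pi_nT\to X_nT.$$

Induction using (C1) and (C2) gives one more fact.

**(C5)** Suppose $A\to A'$ is equivariant and $\Gamma(A)\to\Gamma(A')$ is injective, with cokernel even and free over the group ring. Then $A'$ is obtained from $A$ by attaching free even cells.

**Lemma 2.2.** Let $A$ be a connected $\mathbb E_2$-ring with $\pi_*A$ even and $\Gamma(A)$ even and torsion-free. Then $\pi_*A$ and $H_*A$ are polynomial, and $A\to\mathbb F_p$ induces an exact sequence
$$0\to Q\pi_*A\to QH_*A\xrightarrow{\varepsilon}\bigoplus_i\mathbb F_p\zeta_i\to0.$$

*Proof.* By (C5), $A$ has even cells. Let $A_n$ be its $2n$-skeleton. Put $A_0'=MU$. Obtain $A_n'$ from $A'_{n-1}$ by tensoring with one polynomial $\mathbb E_2$-ring $\mathbb S[y]$, $|y|=2n$, for each $2n$-cell of $A$ [Lu].

By evenness, a map $A_{n-1}\to A'_{n-1}$ extends over $A_n$. Alter the extension by the new variables. This gives $A_n\to A_n'$ inducing an isomorphism
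$$\pi_{2n}(A_n/A_{n-1})\cong\pi_{2n}(A'_n/A'_{n-1}).$$
In the colimit, $\Gamma(A)\to\Gamma(A')$ is split injective by (C2). By (C5) and evenness of $\pi_*A$, the ring $A$ is a retract of $A'$.

A graded retract of a connected polynomial algebra is polynomial. The exact sequence holds for $A'$ by Milnor's computation for $MU$, and it passes to the retract. ∎

Let $D_j$ denote the weight $j$ part of the free $\mathbb E_2$-algebra functor. The next lemma is a case of [HL].

**Lemma 2.3.** Let $B$ be an $\mathbb E_1$-algebra over an $\mathbb E_2$-ring $U$. Let $Y$ have as underlying spectrum a finite sum of spheres of one positive dimension. If $Y\to U$ is null in $B$, then so is $U\otimes D_jY\to U$ for every $j\ge1$. This holds equivariantly.

*Proof.* Let $F$ be the free $\mathbb E_2$-ring on $Y$. Let $F'$ be the $\mathbb E_1$-$F$-algebra obtained by attaching cells along $Y$. It maps to $B$ and to $\mathbb S$.

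Both $\mathbb S\otimes_FF'$ and $\mathbb S\otimes_F\mathbb S$ are free $\mathbb E_1$-rings on $\Sigma Y$, and the map between them is an isomorphism on generators. So $F'\simeq\mathbb S$. Thus $F\to B$ factors through the augmentation, and the claim follows by $U$-linearity. ∎

### 2.3. Spoke spheres

Let $\lambda$ be a faithful complex character of $C$. Refining the representation spheres by skeleta gives $C$-spectra
$$\cdots\to S^{d,j}\to S^{d,j+1}\to\cdots,\qquad S^{d,d+2r}=S^{d+r\lambda}\quad(r\in\{0,\pm1,\dots\}),$$
with $S^{d,j}/S^{d,j-1}=C_+\otimes S^j$.

For $j-d$ odd these are the spoke spheres of [HSW]. The underlying spectrum is then a sum of $j$-spheres with homology $L$. The map to the top cell embeds $L$ in $\mathbb Z[C]$ as the augmentation ideal.

We have $\pi_dX^t=\mathrm{colim}_{j\to-\infty}[S^{d,j},X]$, so a map $S^{d,j}\to X$ has a *Tate class* in $\pi_dX^t$. The obstruction to extending such a map over $S^{d,j+1}$ lies in $\pi_jX$. Hence:

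**(T)** If $X$ is $j$-connective, every element of $\pi_dX^t$ is the Tate class of a map $S^{d,j}\to X$.

## 3. The ring $BP_{\mu_p}$

### 3.1. Construction

The element $p\in\pi_0\mathbb S^t$ vanishes in $\mathbb Z^t$, so it lifts to $(\tau_{\ge2p-3}\mathbb S)^t$. By (T), it is the Tate class of a map $S^{0,2p-3}\to\mathbb S$. A map of this kind was studied by Wilson and by Hill; see [HSW]. Let $M_1$ be obtained from $\mathbb S$ by attaching $\mathbb E_2$-cells along it.

For $n=p-1,p,\dots$ in turn, attach free $2n$-cells along a minimal free $\mathbb Z[C]$-cover $F_n$ of the current $\pi_{2n-1}$. Define $M$ to be the colimit.

Then $\pi_*M$ is even, and as a $C$-module
$$\Gamma(M)=\mathbb Z\oplus\Sigma^{2p}L\oplus\bigoplus_n\Sigma^{2n+2}F_n.\tag{1}$$
So Lemma 2.2 applies to $M$. By minimality,
$$\text{the image of }\pi_{2n}M\to F_n\text{ lies in }(p,g-1)F_n.\tag{2}$$

By the Hopkins–Mahowald theorem [MNN, Theorem 4.18], $\mathbb F_p$ is the free $\mathbb E_2$-ring with $p=0$. We therefore get $\mathbb E_2$-maps
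$$\mathbb F_p\to M_1^t\to M^t.$$
A genuine $C$-ring amounts to a Borel ring together with a ring mapping to its Tate spectrum [NS, §II.4]. This proves Theorem A(3).

The composite $\mathbb F_p\to M^t\to\mathbb F_p^t$ is the Tate-valued Frobenius $\varphi$. Indeed, $\varphi$ also factors through $\mathbb Z^t$ [NS, Corollary IV.4.13], and an $\mathbb E_2$-map $\mathbb F_p\to\mathbb Z^t$ is unique because $\pi_1\mathbb Z^t=0$.

### 3.2. Standard classes

Regard $M$ as an algebra in $\mathbb E_1$-rings, and let $M^{op}$ be its opposite. In this subsection $U$ is either $\mathbb Z\otimes M$ or $M^{op}\otimes M$.

The maps from $\mathbb F_p$ to the Tate spectra of the two factors give an $\mathbb E_2$-map $\iota:\mathcal A\to U^t$. Its composite with $U^t\to\mathcal A^t$ is the Frobenius of $\mathcal A$.

A *standard class* $z_i$ is a map $S^{d_i,n_i}\to U$ with Tate class $\iota(\epsilon_i)$. We use the same name for the induced homomorphism $L\to\pi_{n_i}U$.

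**Lemma 3.1.** The image of $z_i(1)$ in $\pi_*\mathcal A$ is a nonzero multiple of $\zeta_i$.

*Proof.* Let $T$ be an $\mathbb F_p$-module with trivial action. A map $S^{d_i,n_i}\to T$ induces on underlying homotopy, up to a fixed unit, the $\pi_{n_i}T$-component of its Tate class.

The components of $\varphi(x)$ are the Dyer–Lashof operations on $x$, up to units. For odd $p$ the relevant component of $\varphi(\epsilon_i)$ is $\beta Q^{p^{i-1}}\epsilon_i=\pm\zeta_i$ [St]. For $p=2$ it is $\epsilon_i^2=\zeta_i$. ∎

**Lemma 3.2.** Suppose $\pi_jU=0$ for $pn_i<j<n_{i+1}$.

1. If $i=0$, or if a standard class $z_i$ exists, then a standard class $z_{i+1}$ exists.
2. Let $B$ be an equivariant $\mathbb E_1$-$U$-algebra with $\pi_*U\to\pi_*B$ onto. If $i\ge1$ and $z_i$ is null in $B$, then $z_{i+1}$ can be chosen null in $B$.

*Proof.* For $i=0$, put $Y=U$. For $i\ge1$, put $Y=U\otimes D_p(S^{d_i,n_i})$, mapping to $U$ by $z_i$.

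For $i\ge1$, Steinberger [St] shows that $\epsilon_{i+1}$ is obtained from $\epsilon_i$, up to sign, by the top $\mathbb E_2$ Dyer–Lashof operation. So $\epsilon_{i+1}$ comes from $\mathbb F_p\otimes D_pS^{d_i}$. The map $\iota$ is $\mathbb E_2$ and $(-)^t$ is lax symmetric monoidal. Hence $\iota(\epsilon_{i+1})$ lifts to $Y^t$.

The spectrum $Y$ is $pn_i$-connective. Its bottom homotopy group is $\mathrm{Sym}^pL$, or $\mathbb Z$ if $i=0$, and this has no odd Tate cohomology. So the class lifts to $(\tau_{>pn_i}Y)^t$. By (T), it is represented by a map
$$S^{d_{i+1},pn_i+1}\to Y.$$
By hypothesis, the composite to $U$ extends over $S^{d_{i+1},n_{i+1}}$. This proves (1).

In (2), the map $Y\to B$ is null by Lemma 2.3. So the image of $z_{i+1}$ in $B$ factors through $S^{d_{i+1},n_{i+1}}/S^{d_{i+1},pn_i+1}$. Since $\pi_jB=0$ for $pn_i<j<n_{i+1}$, it factors through the top cell. That cell is free, so this map lifts to $U$. Subtracting the lift does not change the Tate class. ∎

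### 3.3. The homology of $M$

**Proposition 3.3.** $QH_*M$ is $L$ in each degree $n_i$, $i\ge1$, and zero otherwise.

*Proof.* Assume the claim below degree $2n$, where $n_i<2n\le n_{i+1}$. Write $Q=Q_{2n}H_*M$.

If $i\ge1$, then by (1) and (C3), Lemma 2.1 applies to the subalgebra of $P(M)$ generated below degree $2n+2$. In degree $2n+2$ this subalgebra is the module of decomposables, while $P_{2n+2}(M)$ is free. It follows that $Q$ is free if $2n<n_{i+1}$, and is $L$ plus a free module if $2n=n_{i+1}$. For $i=0$ the same conclusion is immediate from (1).

Suppose $f$ generates a free summand of $Q$, so that $\mathrm{tr}f\notin pQ$. We can arrange that $\varepsilon(f)=0$ without changing $\mathrm{tr}f$. This is automatic unless $2n=n_{i+1}$. In that case Lemma 3.2 applies to $\mathbb Z\otimes M$ by the inductive hypothesis. With Lemma 3.1 it gives $t\in Q$ such that $\mathrm{tr}\,t=0$ and $\varepsilon(t)\ne0$, and we add a multiple of $t$ to $f$.

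By Lemma 2.2, $f$ now comes from $\pi_{2n}M$. By (C3) and (1), the trace of its image in $F_n$ is not divisible by $p$. This contradicts (2). ∎

Since $MU$ has even cells, there is a nonequivariant $\mathbb E_2$-map $MU\to M$. Fix one, and restrict it to $BP$. The logarithm coefficient $\ell_i\in H_{n_i}BP$ has $\varepsilon(\ell_i)\ne0$, so it generates $Q_{n_i}H_*M=L$ over $\mathbb Z[C]$. The product of the translates of $BP\to M$ by $1,g,\dots,g^{p-2}$ is therefore a homology isomorphism. This proves Theorem A(1).

*Remark.* For $p=2$ we may take the first attaching map to be the equivariant Hopf map, up to sign. It vanishes in $MU_{\mathbb R}$, and all other cells are free and even. This gives $M\to MU_{\mathbb R}\to BP_{\mathbb R}$, which is an underlying equivalence by inspection of homology.

## 4. Killing a tail of generators

From now on we allow scalars in $\mathcal O$. We work in modules over the étale extension $\mathbb S_{\mathcal O}$ of the sphere [HA, Theorem 7.5.0.6], and we keep the names $M,L,\Lambda$ for the extended objects. Facts (C1)–(C5) and Lemmas 3.1 and 3.2 hold unchanged.

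Put $U=M^{op}\otimes M$. An $\mathbb E_1$-$U$-algebra is a left $U$-module in $\mathbb E_1$-rings. In particular the bimodule $M$ is one, and its unit is the multiplication $\mu:U\to M$.

By evenness, $\pi_*U$ is polynomial over the left copy of $M_*$, on any lifts of generators of $H_*M$. It is concentrated in degrees divisible by $2p-2$. So all standard classes exist. By Lemma 3.1, any choice of them gives
$$\pi_*U=M_*\otimes\mathrm{Sym}\Big(\bigoplus_iz_iL\Big).$$

Call $z_i$ *normalized* if $\mu z_i$ is null. The Tate class of $\mu z_i$ is zero, since it comes from $\pi_{d_i}\mathbb F_p$. So we can normalize $z_i$ by subtracting $\mu z_i$, placed in the left factor. Fix normalized classes $z_1,\dots,z_m$, and put
$$A_*=M_*\otimes\mathrm{Sym}(z_1L\oplus\dots\oplus z_mL)\subset\pi_*U.$$

**Proposition 4.1.** There is an equivariant $\mathbb E_1$-$U$-algebra $B$, with an algebra map $B\to M$, such that $A_*\to\pi_*B$ is an isomorphism. For each $i>m$, some standard class $z_i$ is null in $B$, and hence normalized.

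*Proof.*

**Step 1: a nonequivariant test.** Let $V$ be a polynomial $\mathbb E_2$-$\mathcal O$-algebra with $p-1$ generators in each degree $n_i$, $i>m$. The cells of $M$ are even. So (C3) and (C4) give an $\mathbb E_2$-map $\mathcal O\otimes M\to V$ that is an isomorphism on indecomposables in those degrees.

Let $a_1,a_2,\dots$ be polynomial generators of $A_*$. The map $U\to\mathcal O\otimes M\to V$ identifies $V$ with the iterated cofiber $U/(a_1,a_2,\dots)$. For a connected $U$-algebra $B$, put
$$\widetilde B=V\otimes_UB=\mathrm{colim}_r\,B/(a_1,\dots,a_r).$$
We claim:

- (a) If $\pi_j\widetilde B=0$ for odd $j<2n$, then $\pi_{2n}B\to\pi_{2n}\widetilde B$ is onto.
- (b) If $\widetilde B\simeq\mathcal O$, then $A_*\cong\pi_*B$.

The colimit stabilizes in each degree, so we may descend on $r$. Suppose $Y$ is connective and $Y/a$ has no odd homotopy below degree $2n$. Then $a$ acts surjectively on the odd homotopy of $Y$ in that range, so this odd homotopy vanishes. Hence $\pi_{2n}Y\to\pi_{2n}(Y/a)$ is onto, which gives (a). In case (b), the same argument shows that $a_1,a_2,\dots$ is a regular sequence on $\pi_*B$ with quotient $\mathcal O$.

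**Step 2: the cell modules.** Put $\Gamma_U(B)=\pi_*\mathrm{Bar}(\mathcal O\otimes_UB)$. The algebra maps
$$\mathcal O\otimes_UB\to\mathcal O\otimes_U\mathcal O\to\mathcal O\otimes_{\mathcal O\otimes M}\mathcal O$$
induce an equivariant map $c:\Gamma_U(B)\to\Gamma(M)$. The composite of $c$ with $\Gamma(M)\to\Gamma(V)$ is the map induced by $\widetilde B\to\mathcal O$.

Let $\Gamma'\subset\Gamma(M)$ be dual to the quotient of $P(M)$ by its generators of degree at most $2p^m$. Then $\Gamma'_{2p^{m+1}}=L$, and by Lemma 2.1,
$$\Gamma'_j\text{ is free for all }j>2p^{m+1}.\tag{3}$$
The map $\Gamma'\to\Gamma(V)$ is an isomorphism, since its dual is an isomorphism on polynomial generators.

Suppose $B$ has only odd cells, all of dimension at least $n_{m+1}+1$. Then the dual of $c$ is a ring map that kills the low generators for degree reasons. So $c$ lands in $\Gamma'$.

**Step 3: induction.** We construct algebras $B_n\to M$ with odd cells, such that $c$ identifies $\Gamma_U(B_n)$ with $\Gamma'_{\le2n}$. Start with $B_n=U$ for $2n=n_{m+1}$.

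Given $B_n$, fact (C2) shows that $\pi_j\widetilde B_n=0$ for $0<j<2n$, and that $\pi_{2n}\widetilde B_n\cong\Gamma'_{2n+2}$. By (a) we get a surjection
$$\kappa:\pi_{2n}B_n\to\Gamma'_{2n+2}.$$
It kills $A_{2n}$. When $2n=n_i$, its restriction to $z_iL$ is the double suspension, which is a split injection of $\mathcal O$-modules.

If cells are attached along $s:F\to\pi_{2n}B_n$, then $c|_F=\kappa s$ by naturality. Taking $s$ to be an equivariant surjection from a free module shows that $\kappa$ is equivariant.

At the first step, attach cells along a normalized class $z_{m+1}$. Since $\pi_{2n}U=A_{2n}\oplus z_{m+1}L$, the map $\kappa z_{m+1}$ is an isomorphism.

At every later step, (3) gives an equivariant section $s$ of $\kappa$. The copy of $M_{2n}$ in $A_{2n}$ splits $\pi_{2n}B_n\to M_{2n}$, so we may assume that $s$ maps to zero in $M$. Attach free cells along $s$.

In both cases the map to $M$ extends, and we obtain $B_{n+1}$.

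**Step 4.** For $B=\mathrm{colim}\,B_n$, fact (C2) gives $\widetilde B\simeq\mathcal O$. So $A_*\cong\pi_*B$ by (b). The class $z_{m+1}$ is null in $B$, and Lemma 3.2(2) supplies the later $z_i$. ∎

## 5. The rings $R$

Let $N=N_C^G$ be tensor induction, a symmetric monoidal functor. Put $W=NM$, so that $NU=W^{op}\otimes W$. Since $G$ is abelian, $\gamma$ acts as an equivariant $\mathbb E_2$-automorphism of $W$.

Choose an equivariant $\mathbb E_2$-map $\alpha:W\to W$ as follows. If $q=1$, take $\alpha=\gamma$. If $q>1$, allow any $\alpha$ that agrees with $\gamma$ on $NM_1$.

Let $W_\alpha$ be the bimodule $W$ with its right action twisted by $\alpha$. It is a right $NU$-module in $\mathbb E_1$-rings. Define
$$R=W_\alpha\otimes_{NU}NB.$$
This is an $\mathbb E_1$-ring with $G$-action under $W$.

Let $\mu_\alpha:NU\to W$ be the map $a\otimes b\mapsto a\,\alpha(b)$. Using the normalized classes of §4, define $t_i:\Lambda\to\pi_{n_i}W$ to be the $G$-linear extension of $\mu_\alpha z_i$.

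Let $T_*$ be the image of $W_*\to\pi_*(\mathbb F^{\otimes q})$. The group $C$ acts trivially on $\mathbb F^{\otimes q}=N\mathbb F$.

**Lemma 5.1.**

1. If $q>1$, the image of $t_i(1)$ in $T_*$ is a nonzero multiple of $\zeta_i$, placed in the first two factors.
2. $W_*=\mathrm{Sym}(\bigoplus_i\Lambda t_i)$.

*Proof.* For $\alpha=\gamma$, part (1) is Lemma 3.1. As in the proof of that lemma, the image of $t_i(1)$ depends only on its Tate class. The class $\iota(\epsilon_i)$ comes from $(M^{op}\otimes M_1)^t$, so its image does not depend on $\alpha$. This proves (1).

By Lemma 2.2, $W_*$ is polynomial, with
$$Q_{n_i}W_*=(\gamma-1)\Lambda\subset\Lambda=Q_{n_i}H_*W.$$
Since $z_i$ is normalized, $z_i(1)$ maps to $(-\ell,\ell)\in QH_*U$ for some generator $\ell$ of $L$. For $\alpha=\gamma$ it follows that $t_i(1)$ maps to $(\gamma-1)\ell$, which proves (2).

For general $\alpha$ we have $q>1$. Then $Q_{n_i}W_*\to Q_{n_i}T_*$ is a surjection of nonzero cyclic modules over the local ring $\mathcal O[G]$. Such a map detects generators, so (2) follows from (1). ∎

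The case $q=1$, $\mathcal O=\mathbb Z$ is Theorem A(2).

Nonequivariantly, $B$ is the iterated cofiber of $U$ by bases of the $z_iL$ for $i>m$. Hence $NB$ is the iterated cofiber of $NU$ by their translates. These map to a regular sequence in $W_*$ by Lemma 5.1. So the Tor spectral sequence gives
$$R_*=W_*/(\Lambda t_i:i>m)=\mathrm{Sym}(\Lambda t_1\oplus\dots\oplus\Lambda t_m).\tag{4}$$

## 6. The height of $R$

The orientation of the first factor $M$ gives a $p$-typical formal group law $F$ over $W_*$. The action gives a strict isomorphism $\phi:F\to\gamma F$. Put
$$\theta=(\gamma^{q-1}\phi)\circ\dots\circ(\gamma\phi)\circ\phi:F\to gF.$$
Let $\phi_i$ and $\theta_i$ be the coefficients of $y^{p^i}$ in $\phi(y)$ and $\theta(y)$. Comparing logarithms gives $\phi_i=(1-\gamma)\ell_i$ in $QH_*W$. So the translates of the $\phi_i$ generate $W_*$, and those with $i\le m$ generate $R_*$.

Let
$$X=\mathrm{Spec}(\overline{\mathbb F}\otimes R_*)=X_1\times\dots\times X_m,$$
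where $X_j$ is the $e$-dimensional vector space dual to $\Lambda t_j$. A subscript $x$ denotes specialization at a point $x\in X$.

### 6.1. Fixed points

**Lemma 6.1.** Let $x\ne0$ be fixed by $C$. Then $\theta_x(y)\not\equiv y\pmod{y^{p^{qm}+1}}$, and $F_x$ has height at most $h$.

*Proof.* Suppose the congruence holds. If $q=1$, then $\theta=\phi$, and $x=0$ at once.

Let $q>1$. Modulo decomposables, $\theta_i\equiv\sum_{a<q}\gamma^a\phi_i$. So the ring
$$W_*/(p,\ (g-1)W_*,\ \theta_1,\theta_2,\dots)$$
is generated by the $\gamma^a\phi_i$ with $0\le a\le q-2$. Their images in $T_*$ are Milnor generators between adjacent factors, which are algebraically independent. This ring is therefore $T_*$. It follows that $x$ factors through $T_*$ in degrees at most $n_{qm}$.

Over $T_*$ we have $\phi^{-1}(y)=y+\sum\zeta_iy^{p^i}$. Apply Lemma 5.1(1) and (4). Modulo $y^{p^{qm}+1}$, each $(\gamma^a\phi^{-1})_x$ is then an additive polynomial of degree at most $p^m$.

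The composite of these $q$ polynomials has degree at most $p^{qm}$ and is congruent to $y$, so it equals $y$. Each polynomial is then $y$. Thus all $\gamma^at_i(1)$ vanish at $x$, a contradiction.

For the height, note that $\theta_x$ is a nontrivial $p$-th root of unity in the domain $\mathrm{End}(F_x)$. So $p$ is a unit times $(\theta_x-1)^{p-1}$. The endomorphism $\theta_x-1$ has height at most $qm$, so $F_x$ has height at most $(p-1)qm=h$. ∎

### 6.2. Free points

The remaining points are controlled by the choices in the construction.

**Lemma 6.2.** Let $i>m$ and $f\in R_{n_i}$. The choices can be changed so that $t_1,\dots,t_m$ are unchanged, $W_*\to R_*$ is unchanged below degree $n_i$, and $v_i\in R_*/p$ changes by $\mathrm{tr}_Gf$.

*Proof.* Regard $R_*$ as a subring of $W_*$ by (4). We first find a free $\mathcal O[G]$-module $F'$ and an equivariant, $\mathcal O$-split injection $\kappa:\Lambda\to F'$ with the following property. For any equivariant $\delta:F'\to R_{n_i}$, the relations $t_i$ can be replaced by $t_i+\delta\kappa$ without affecting lower degrees.

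Suppose $q>1$. By (1) and (C5), $W$ is obtained from $NM_1$ by attaching free even cells. Let $F'$ be the cell module in dimension $n_i$, and let $\kappa$ be the double suspension. It is split injective by (C3) and (1), since $i\ge2$. Alter $\alpha$ by $\delta$ on these cells, and extend over the higher cells by evenness. By (C4), $t_i$ changes by $\delta\kappa$.

Suppose $q=1$. Lift $\delta$ along the isomorphism $\mu_\gamma:\mathrm{Sym}(\bigoplus_{j\le m}z_jL)\to R_*$. For $i>m+1$, add the lift to the section $s$ in Step 3 of Proposition 4.1. For $i=m+1$, add it to $z_{m+1}$ through the top cell of the spoke sphere. The lift lies in $A_*$ and vanishes in $M$, so these are permitted choices.

Now $v_i=p\ell_i$ in $QH_*W$. So $v_i=t_i(\lambda)$ plus decomposables, where $\lambda$ is a unit times $(\gamma-1)^{e-1}$. This is a nonzero invariant of $\Lambda/p$. Hence $\kappa(\lambda)\equiv\mathrm{tr}_Gb\pmod p$ for some member $b$ of a basis of $F'$. Take $\delta(b)=-f$. ∎

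For $x\in X$, let $S(x)$ be the set of $s$ for which the $X_s$-component of $x$ is nonzero.

**Lemma 6.3.** Suppose the $X_j$-component of $x$ is not fixed by $C$, and $i-j$ is a nonempty sum of elements of $S(x)$. Then $(\mathrm{tr}_Gf)(x)\ne0$ for some $f\in\overline{\mathbb F}\otimes R_{n_i}$.

*Proof.* Restrict linear forms on $X_s$ to the orbit $b\mapsto\gamma^bx$. They give a translation-invariant space of functions on $\mathbb Z/p^k$. Every nonzero such space is spanned by $\binom b0,\dots,\binom br$ for some $r$.

For $s\in S(x)$, this space contains the constant function 1. For $s=j$ we have $r\ge q$, since $g-1=(\gamma-1)^q$ acts nontrivially. By Lucas's theorem,
$$\sum_{b\in\mathbb Z/p^k}\binom bq^{p-1}\binom b{q-1}=-1.$$
So a product of $p$ linear forms on $X_j$ has nonzero trace at $x$.

Finally, $n_i=p^{i-j}n_j+n_{i-j}$. Iterating this identity shows that $n_i-pn_j$ is a sum of numbers $n_s$ with $s\in S(x)$. Multiply by the corresponding linear forms that equal 1 on the orbit. ∎

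**Proposition 6.4.** After enlarging $\mathcal O$, one can choose $R$ so that $v_1,\dots,v_h$ vanish simultaneously on $X$ only at the origin.

*Proof.* Lemma 6.1 handles the $C$-fixed points, for all choices. When $p=2$ every point is fixed, since $g=-1$ on $\Lambda$, and we are done.

The other points are covered by the sets $X_{S,j}$, on which $S(x)=S$ and the $X_j$-component is not fixed by $C$. Such a set has dimension $e|S|$. For $s\le m$, the function $v_s$ is a nonzero linear form on $X_s$ plus a function of the earlier components. So the zero locus of $v_1,\dots,v_m$ in $X_{S,j}$ has dimension at most $(e-1)|S|$.

Call $i$ *usable* for $(S,j)$ if $i-j$ is a nonempty sum of elements of $S$. Treat $i=m+1,\dots,h$ in order. For each $(S,j)$ for which $i$ is usable, consider the irreducible components of
$$X_{S,j}\cap\{v_1=\dots=v_{i-1}=0\}.$$
By Lemma 6.3, the $f$ for which $v_i+\mathrm{tr}_Gf$ vanishes on a given component lie in a proper affine subspace. Choose $f$ outside these finitely many subspaces, enlarge $\mathcal O$ so that $f$ is defined, and apply Lemma 6.2. Each usable $i$ now lowers the dimension.

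It remains to count. Let $a=\max S$. The classes $j+s$ modulo $a$, for $s\in S$, are distinct. Each has at least $e-1$ members in $(m,em]$. Every such member exceeds $j+s-a$, so it equals $j+s+ra$ with $r\ge0$ and is usable.

The final zero locus in $X_{S,j}$ therefore has dimension at most zero. It is stable under the weighted scaling action and omits the origin, so it is empty. ∎

For this choice, the polynomial ring $R_*$ is finite over $\mathcal O[v_1,\dots,v_h]$, hence free. Poincaré series give its rank:
$$\rho=\frac{\prod_{i\le h}(p^i-1)}{\prod_{j\le m}(p^j-1)^e}.\tag{5}$$
This is prime to $p$.

## 7. The map to Lubin–Tate theory

Here $R$ is any of the rings of §5. Let $x$ be a nonzero $G$-fixed $\mathbb F$-point of $X_m\subset X$.

Then $\phi_x(y)=y+ay^{p^m}+\cdots$, with $a\ne0$, is an automorphism of $F_x$. By Lemma 6.1 its order is exactly $p^k$. So $p$ is a unit times $(\phi_x-1)^e$, and $F_x$ has height $h$.

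**Lemma 7.1.** The differentials $dv_1,\dots,dv_h$ form a basis of the cotangent space of $X$ at $x$.

*Proof.* Their common kernel is $G$-stable, because $\gamma v_i\equiv v_i$ modulo $(p,v_1,\dots,v_{i-1})$. Since $G$ is a $p$-group, it suffices to show that a fixed vector in this kernel is zero. Regard such a vector as a point $\tilde x$ over the dual numbers.

Since $v_1,\dots,v_{h-1}$ vanish at $\tilde x$, the deformation $F_{\tilde x}$ is trivial [LT]. Since $v_h$ is constant, the trivialization is strict. Lifts of automorphisms are unique, so $\phi_{\tilde x}$ is strictly conjugate to $\phi_x$.

Hence $\phi_{\tilde x}(y)=y+ay^{p^m}+\cdots$. Thus $\tilde x$ and $x$ agree on $\phi_1,\dots,\phi_m$ and their translates, which generate $R_*$. ∎

Write $I_h=(p,v_1,\dots,v_{h-1})$. By the lemma, this sequence is regular near $x$. Moreover, $v_h^{-1}R_*/I_h$ has a direct factor $\mathbb F[t^{\pm1}]$ containing $x$, with $|t|=n_m$.

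Let $E$ be the Lubin–Tate theory of $(\mathbb F,F_x)$, with its Goerss–Hopkins–Miller action [GH]. Let $\mathfrak m\subset E_0$ be the maximal ideal. The following is a form of the Hopkins–Miller rigidity argument.

The ring $E_*R=E_*BP\otimes_{BP_*}R_*$ is flat over $R_*$. It is commutative, being a quotient of $E_*W$. The point $x$ and the identity of $F_x$ determine a maximal ideal $\mathfrak p\subset E_0R$ with residue field $\mathbb F$. Let $G$ act on $E$ through $\langle\phi_x\rangle$, choosing the direction so that the diagonal action fixes $\mathfrak p$.

By Lazard's theorem, isomorphisms between formal groups of height $h$ form a pro-étale scheme. So the factor of $E_0R/\mathfrak m$ lying over $\mathbb F[t^{\pm1}]$ is ind-étale over $\mathbb F$, and
$$(E_0R)_{\mathfrak p}/\mathfrak m=\mathbb F.$$
The Ore localization $(E\otimes R)_{\mathfrak p}$ inherits the action [HA, §7.2.3], and $I_h$ is regular on its homotopy. Therefore $E\to(E\otimes R)_{\mathfrak p}$ is a $K(h)$-equivalence. We obtain an equivariant $\mathbb E_1$-map
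$$R\to L_{K(h)}(E\otimes R)_{\mathfrak p}\simeq E.$$
Together with (4) and (5), this proves Theorem B.

Now choose $R$ as in Proposition 6.4, with $\mathbb F\supseteq\mathbb F_{p^m}$. Put $\Delta=\mu_{p^m-1}$. The point $x$ vanishes in degrees not divisible by $n_m$. So the scalings $y\mapsto\omega y$, for $\omega\in\Delta$, are automorphisms of $F_x$ that commute with $\phi_x$ and fix $\mathfrak p$.

The construction is thus $G\times\Delta$-equivariant, with $\Delta$ acting trivially on $R$. It gives a map $R\to E^{h\Delta}$.

We have $\pi_*L_{K(h)}R=(v_h^{-1}R_*)^\wedge_{I_h}$. The factor $\mathbb F[t^{\pm1}]$ gives a $G$-invariant central idempotent in this ring. The corresponding factor of $L_{K(h)}R$ maps to $E^{h\Delta}$ by an isomorphism modulo $I_h$, hence by an equivalence. So
$$L_{K(h)}R\simeq E^{h\Delta}\times R'\tag{6}$$
as $\mathbb E_1$-rings with $G$-action, for some $R'$.

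## 8. Fixed points and Euler characteristics

Keep this choice of $R$. The next lemma uses J. Smith's idempotents [Ra, Appendix C]. The idea of making the action free by tensoring with a finite complex is due, for Lubin–Tate theory, to Meier–Naumann–Noel.

**Lemma 8.1.** There is a nonzero finite spectrum $Z$ with even cells such that $R_jZ$ is a free $\mathcal O[G]$-module for all large $j$.

*Proof.* Put $d=p^{qm}$. Consider the partition $(p-1)(d-1,d-2,\dots,0)$, of size $r$. Its hook lengths are prime to $p$, so its Young symmetrizer gives an idempotent in $\mathbb Z[\Sigma_r]$. Let $Z$ be the corresponding summand of $(\Sigma^\infty\mathbb{CP}^d)^{\otimes r}$.

On the $r$-th tensor power of a $d$-dimensional vector space, this idempotent cuts out the Steinberg module. That module is projective over $GL_d(\mathbb F_p)$ [Hu, Chapter 9]. Every element of order $p$ in $GL_d(\overline{\mathbb F})$ is conjugate into $GL_d(\mathbb F_p)$, so it acts freely on this module.

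Let $x\ne0$ be $C$-fixed. By Lemma 6.1, $C$ acts nontrivially on the fiber of $\widetilde R_*\mathbb{CP}^d$ at $x$. So it acts freely on the fiber of $R_*Z$.

The module $\hat H^0(C;\overline{\mathbb F}\otimes R_*Z)$ is finitely generated over the invariant ring. We show that its completions away from the origin vanish. At a free orbit, the completion of $\overline{\mathbb F}\otimes R_*Z$ is induced. At a fixed point, its adic filtration has free graded pieces.

So this Tate group is finite-dimensional. Hence $R_jZ$ is free over $C$, and thus over $G$, for large $j$. ∎

Choose $j_0$ large, and put $Y=\tau_{\ge j_0}(R\otimes Z)$.

**Lemma 8.2.** $Y$ is built from finitely many $R$-module cells $\Sigma^jG_+\otimes R$. Their signed number $c$ satisfies $c|G|=\mathrm{rank}\,H_*Z$.

*Proof.* The group $\pi_*Y$ is finitely generated over the Noetherian graded local ring $R_*\rtimes G$. By (4) and Lemma 8.1, the Koszul complex computing $\mathbb F\otimes^{\mathbb L}_{R_*}\pi_*Y$ is a bounded complex of free $\mathbb F[G]$-modules. So $\mathrm{Tor}^{R_*\rtimes G}(\mathbb F,\pi_*Y)$ is bounded, and the minimal free resolution of $\pi_*Y$ is finite.

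Realize this resolution by successively taking fibers of maps from free modules. Comparing ranks over $R_*$ gives the formula for $c$. ∎

Since $(G_+\otimes R)^{hG}\simeq R$, the spectrum $Y^{hG}$ is built from finitely many shifts of $R$, with signed number $c$.

*Proof of Theorem C.* The cofiber of $Y^{hG}\to R^{hG}\otimes Z$ is bounded above and has finitely generated homotopy groups. So $R^{hG}\otimes Z$ has finitely generated homotopy groups. By the thick subcategory theorem [HS], $Z$ generates all finite spectra, so the same holds for $R^{hG}$.

It follows that
$$eo\otimes Z\text{ and }Y^{hG}\text{ are connective of finite type and have equivalent high connective covers.}\tag{7}$$

Let $K$ be finite of type greater than $h$. By Landweber's filtration theorem [La], $MU_*K$ has a finite filtration whose quotients are shifts of $MU_*/I_n$ with $n>h$. By Proposition 6.4, $\mathrm{Tor}^{MU_*}(R_*,MU_*K)$ is finite. So $\pi_*(R\otimes K)$ is finite.

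By (7), $\pi_*(eo\otimes Z\otimes K)$ is finite, and hence so is $\pi_*(eo\otimes K)$. Thus the completion of $eo$ is fp of type at most $h$.

The map $L_{K(h)}(X^{hG})\to(L_{K(h)}X)^{hG}$ is an equivalence when $X$ is induced or bounded above. By Lemma 8.2 it is an equivalence for $R\otimes Z$, and hence for $R$. So
$$L_{K(h)}eo\simeq(L_{K(h)}R)^{hG}.$$
By (6) this has $E^{h(G\times\Delta)}$ as a factor. In particular it is nonzero, so the fp type is exactly $h$. ∎

*Proof of Theorem D.* Write $h=em$, and take $R$ as above. For an $\mathbb S_{\mathcal O}$-module $X$ with $\pi_*(X\otimes K)$ finite, put
$$\chi(X)=\sum_i(-1)^i\,\mathrm{length}_{\mathcal O}\,\pi_i(X\otimes K).$$
This is additive in cofiber sequences.

Compute $\chi(R)$ with the Landweber filtration of $MU_*K$. A quotient $MU_*/I_{h+1}$ contributes $\pm\rho$. A quotient $MU_*/I_n$ with $n>h+1$ contributes zero, since it is the cokernel of an injective self-map of even degree on $MU_*/I_{n-1}$. The same computation applies to $BP\langle h\rangle$, with 1 in place of $\rho$. Hence
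$$\chi(R)=\rho\,\chi_h(K).$$

The Eilenberg–Mac Lane spectra $\mathcal O$ and $\mathbb F$ are iterated cofibers of even-degree self-maps, starting from $\mathbb S_{\mathcal O}\otimes BP\langle1\rangle$. So $\chi$ vanishes on them, and hence on all bounded modules of finite type. By (7),
$$\mathrm{rank}\,H_*Z\cdot\chi(eo)=\chi(Y^{hG})=c\,\chi(R).$$
By Lemma 8.2, it follows that
$$\rho\,\chi_h(K)=p^k\chi(eo).$$
Since $\rho$ is prime to $p$, the number $\chi_h(K)$ is divisible by $p^k$. For a generalized Moore spectrum, $\chi_h(K)=i_0\cdots i_h$. ∎

## References

- [BH] M. Behrens, M. Hopkins, *Higher real K-theories and topological automorphic forms*, J. Topol. 4 (2011).
- [BHSZ] A. Beaudry, M. Hill, X. D. Shi, M. Zeng, *Models of Lubin–Tate spectra via Real bordism theory*, Adv. Math. 392 (2021).
- [BM] M. Basterra, M. Mandell, *Homology and cohomology of $E_n$ ring spectra*, Algebr. Geom. Topol. 11 (2011).
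- [Ca] C. Carrick, *On the Adams spectral sequence of $eo_2(C_4)$*, arXiv:2611.16531.
- [CH] C. Carrick, M. Hill, *On higher real K-theories and finite spectra*, arXiv:2507.07051.
- [GH] P. Goerss, M. Hopkins, *Moduli spaces of commutative ring spectra*, in Structured Ring Spectra (2004).
- [GKR] S. Galatius, A. Kupers, O. Randal-Williams, *Cellular $E_k$-algebras*, arXiv:1805.07184.
- [HA] J. Lurie, *Higher Algebra* (2017).
- [He] T. Hewett, *Finite subgroups of division algebras over local fields*, J. Algebra 173 (1995).
- [HHR] M. Hill, M. Hopkins, D. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).
- [HKSZ] P. Hu, I. Kriz, P. Somberg, F. Zou, *The $\mathbb Z/p$-equivariant spectrum $BP\mathbb R$ for an odd prime $p$*, arXiv:2407.16599.
- [HL] M. Hill, T. Lawson, *$E_k$-pushouts and $E_{k+1}$-tensors*, preprint (2021).
- [HS] M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory II*, Ann. of Math. 148 (1998).
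- [HSW] J. Hahn, A. Senger, D. Wilson, *Odd primary analogs of Real orientations*, arXiv:2009.12716.
- [Hu] J. Humphreys, *Modular Representations of Finite Groups of Lie Type* (2006).
- [HW] J. Hahn, D. Wilson, *Redshift and multiplication for truncated Brown–Peterson spectra*, Ann. of Math. 196 (2022).
- [La] P. Landweber, *Associated prime ideals and Hopf algebras*, J. Pure Appl. Algebra 3 (1973).
- [Le] I. Levy, *The algebraic K-theory of the K(1)-local sphere*, arXiv:2209.05314.
- [LT] J. Lubin, J. Tate, *Formal moduli for one-parameter formal Lie groups*, Bull. Soc. Math. France 94 (1966).
- [Lu] J. Lurie, *Rotation invariance in algebraic K-theory* (2015).
- [MNN] A. Mathew, N. Naumann, J. Noel, *On a nilpotence conjecture of J. P. May*, J. Topol. 8 (2015).
- [MR] M. Mahowald, C. Rezk, *Brown–Comenetz duality and the Adams spectral sequence*, Amer. J. Math. 121 (1999).
- [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
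- [Pr] S. Priddy, *A cellular construction of BP and other irreducible spectra*, Math. Z. 173 (1980).
- [QZ] R. Quinn, Q. Zhu, *Structured quotients in Real homotopy theory*, arXiv:2606.25898.
- [Ra] D. Ravenel, *Nilpotence and Periodicity in Stable Homotopy Theory* (1992).
- [St] M. Steinberger, Chapter III, §2 of *$H_\infty$ Ring Spectra and their Applications*, Lecture Notes in Math. 1176.
- [Wi] D. Wilson, *Power operations for $H\underline{\mathbb F}_2$ and a cellular construction of $BP\mathbf R$*, arXiv:1611.06958.
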